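\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{property}[theorem]{Property}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dur}{\operatorname{dur}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\Cell}{\mathsf{Cell}}
\newcommand{\Lad}{\mathsf{Ladder}}
\newcommand{\Win}{\mathsf{Window}}
\newcommand{\cC}{\mathcal C}

\title{The Randomized Competitive Ratio of the\\ Online $k$-Taxi Problem Is $\widetilde\Theta(k^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online $k$-taxi problem, $k$ taxis carry passengers between points of a metric space and pay for the distance they drive empty. Coester, Huang, and Poon recently gave the first algorithm that is competitive on all metrics for every $k$. Its ratio is $9^{k-1}$, and an exponential ratio is unavoidable against adaptive adversaries. Against oblivious adversaries, the known lower bound was $\Omega(\log^2 k)$.

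We give a randomized algorithm with competitive ratio $O(k^2\log^5 k)$ against oblivious adversaries on every metric space. A short reduction from chasing small sets gives a lower bound of $\Omega(k^2)$. This determines the randomized competitive ratio of the problem up to a polylogarithmic factor.
\end{abstract}

\section{Introduction}

An instance of the online $k$-taxi problem~\cite{FRR90} consists of a metric space $(V,d)$, the initial locations of $k$ taxis, and requests $(r_1,s_1),(r_2,s_2),\ldots$ that are revealed one at a time. To serve request $t$, some taxi must drive to the pickup $r_t$ and take the passenger to $s_t$. We study the standard ``hard'' version, in which the ride from $r_t$ to $s_t$ is free and all other travel is charged. When $r_t=s_t$ for all $t$, this is the $k$-server problem.

For a long time, finite ratios on general metrics were known only for $k\le3$~\cite{CK19,CP26}. The bounds for larger $k$ grew with the number of points or the aspect ratio of the space~\cite{CK19,BBCS21,BCN23,GKP24}. Coester, Huang, and Poon~\cite{CHP26} removed this dependence with a $9^{k-1}$-competitive randomized algorithm. Their bound holds against adaptive online adversaries, where no algorithm can beat $2^k-1$~\cite{CK19}.

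The usual benchmark for randomized algorithms is the oblivious adversary, which fixes the requests in advance. For this adversary, the results above leave the ratio anywhere between the $\Omega(\log^2k)$ inherited from the $k$-server problem~\cite{BCR23} and $9^{k-1}$.

\subsection{Our Results}

We show that the ratio is quadratic, up to logarithmic factors.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and every metric space, the online $k$-taxi problem admits a randomized algorithm that is $O(k^2\log^5k)$-competitive against oblivious adversaries, with no additive constant.
\end{theorem}

The exponent is optimal. The following bound is a consequence of the lower bound of Bubeck, Coester, and Rabani~\cite{BCR23} for chasing small sets. We include the reduction in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
For every $k$, there is a metric space on which every randomized $k$-taxi algorithm has competitive ratio $\Omega(k^2)$ against oblivious adversaries.
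\end{theorem}

The difficulty in Theorem~\ref{thm:main} is that an offline taxi may be waiting at any earlier destination. The number of plausible locations is unbounded, and so is the number of distance scales among them.

We first compute online a \emph{skeleton} of at most $2k$ points. It is the current configuration of an optimal solution that may hire taxis anywhere but pays rent for them. We prove that an optimal offline solution can be replaced by a hierarchy of partial configurations on the skeleton, one for each scale. All levels of the hierarchy move at a speed bounded by one common clock, whose total is $O(\OPT)$. In addition they make occasional jumps, whose scales sum to $O(k)\cdot\OPT$.

The algorithm then follows this unknown hierarchy by nested applications of multiplicative weights. A set of $2k$ points has only $\widetilde O(k)$ relevant scales. The algorithm skips all other scales and loses a factor of $1+1/\widetilde\Theta(k)$ at each relevant one. Our concern is the competitive ratio only, and we make no claim about running time.

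\subsection{Related Work}

The $k$-server problem has competitive ratio $k$ deterministically~\cite{CKZ26}, and a randomized $O(\log^2k)$ bound was announced in~\cite{OAI26}. For chasing sets of size $k$, equivalently width-$k$ layered graph traversal, Ramesh~\cite{Ram95} gave the first polynomial randomized bound, and the tight bound is $\Theta(k^2)$~\cite{BCR22,BCR23}. Coester and Koutsoupias~\cite{CK19} reduced layered graph traversal to $k$-taxi. As noted in~\cite{CT26}, that reduction needs an adaptive adversary.

Several of our tools come from earlier work. Nested partial configurations, compared by injective matchings, are the building blocks of~\cite{CHP26}. There they belong to the online algorithm, whereas ours describe the offline solution. Raising a common rent until few items survive is the idea behind the Misra--Gries algorithm~\cite{MG82} and \textsc{Landlord}~\cite{You02}. We use multiplicative weights~\cite{FS97} with weight sharing~\cite{HW98}, which Blum and Burch~\cite{BB00} applied to problems with movement costs. Daniely and Mansour~\cite{DM19} stack such algorithms over geometric scales.

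\section{Preliminaries}

We write $X_0$ for the initial configuration, $n$ for the number of requests, and $\OPT$ for the optimal offline cost. An algorithm is \emph{lazy} if it moves only the serving taxi and uses a taxi at the pickup whenever there is one. Every algorithm can be made lazy at no extra cost (see \cite[Appendix~A]{CHP26}). We assume that $k$ exceeds a large absolute constant. Smaller $k$ are covered by the $9^{k-1}$ bound of~\cite{CHP26}, which has no additive constant.

A \emph{signed multiset} is a finitely supported function $z\colon V\to\mathbb Z$. Its \emph{size} $|z|$ is the sum of its values. If $|z|=0$, let $\|z\|$ be the minimum cost of a perfect matching between its positive and negative parts. This is the transportation norm. Define
\[
D(y,z)=\min\bigl\{\|y+U-z\| : U\text{ is a multiset of size }|z|-|y|\bigr\},
\]
which is infinite if $|y|>|z|$. We call a minimizer $U$ a \emph{completion}. The function $D$ is translation invariant and satisfies the triangle inequality. On multisets, it is the minimum cost of an injective matching.

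To remove the free rides, let $\Sigma_t=\sum_{i<t}(s_i-r_i)$. For a multiset $Y$ considered at the moment of pickup $t$, write $\bar Y=Y-\Sigma_t$. An algorithm that has configuration $X_t\ni r_t$ at pickup $t$ pays $\sum_t\|\bar X_t-\bar X_{t-1}\|$, where $\bar X_0=X_0$. A signed multiset $z$ \emph{covers} request $t$ if $z+\Sigma_t$ is a multiset containing $r_t$. Otherwise it \emph{misses} the request. Adding a multiset to $z$ preserves covering.

We present each request $H$ times in a row and call each repetition a \emph{step}. A \emph{process} starts at some step from a signed multiset $z$, its \emph{center}. In each step it sees the request and deterministically chooses a finitely supported distribution over \emph{positions}, which are signed multisets of size $|z|$. Its \emph{movement} in the step is the Wasserstein distance, with respect to $\|\cdot\|$, from its previous distribution.

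\begin{lemma}\label{lem:reduction}
Suppose that for every finite metric with nonzero distances at least $10$, every $X_0$, and every $H$, there is a process with center $X_0$ whose total movement and expected number of misses are both at most $\rho\cdot\OPT$ on every request sequence. Then every metric space has an algorithm with expected cost at most $\rho\cdot\OPT$.
\end{lemma}
\begin{proof}
First let $V$ be finite, rescaled as required, and let $n$ be bounded. For each request, take the step with the smallest miss probability. Sample a position from its distribution, coupled optimally with the previous sample, and move to the corresponding configuration. If a sample misses, serve all remaining requests by an arbitrary lazy rule. This happens with probability at most $\rho\cdot\OPT/H$ and costs at most $n\cdot\operatorname{diam}(V)$. So for any $\varepsilon>0$, a large $H$ gives expected cost at most $\rho\cdot\OPT+\varepsilon$.

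Now let $V$ be arbitrary. A lazy randomized algorithm assigns a distribution on the $k$ taxis to each finite history, so these algorithms form a compact product of simplices. For a fixed sequence and $\varepsilon>0$, the bound $\rho\cdot\OPT+\varepsilon$ is a closed condition. Finitely many such conditions involve only finitely many points, so they can be met together. By compactness, all of them can.
\end{proof}

From now on, $V$ is finite and its nonzero distances are at least $10$.

\section{Algorithm Description}

\subsection{The Skeleton}

A \emph{schedule} for the first $t$ requests is a set of \emph{links} $(i,p)$, $1\le i<p\le t$, that matches some drop-offs $i$ to distinct later pickups $p$. The link $(i,p)$ has length $d(s_i,r_p)$, and $\len(M)$ is the total length of a schedule $M$. An unmatched pickup is a \emph{birth}, and $B(M)$ is the number of births. The links join the requests into $B(M)$ chains, each of which we view as the route of one taxi.

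Let $K=2k$. We define cumulative rents $0=\lambda_0\le\lambda_1\le\cdots$ online. At time $t$, consider
\[
F_t=\min_M\Bigl(\len(M)+\sum_{p\text{ a birth of }M}(\lambda_t-\lambda_{p-1})\Bigr),
\]
where $M$ ranges over the schedules for the first $t$ requests. Let $\lambda_t\ge\lambda_{t-1}$ be the smallest value for which some minimizer has at most $K$ births. It exists because a minimizer has just one birth when $\lambda_t$ is large. Fix such a minimizer $Q_t$. The \emph{skeleton} $Q(t)$ is the multiset consisting of $r_t$ and the points $s_i$, $i<t$, whose drop-offs are unmatched in $Q_t$. Thus $|Q(t)|=B(Q_t)\le K$.

\begin{lemma}\label{lem:rent}
We have $\lambda_n\le\OPT/k$. For $s\le t$, the links of $Q_t$ with pickups in $(s,t]$ have total length at most $(K+1)(\lambda_t-\lambda_s)$.
\end{lemma}
\begin{proof}
With $\lambda_{t-1}$ in place of $\lambda_t$, the minimum is at least $F_{t-1}$. While this parameter is raised to $\lambda_t$, every minimizer has more than $K$ births. Hence $F_t\ge F_{t-1}+K(\lambda_t-\lambda_{t-1})$, and so $F_n\ge2k\lambda_n$. An optimal offline solution gives $F_n\le\OPT+k\lambda_n$, which proves the first statement.

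Extending $Q_{t-1}$ by a birth gives $F_t\le F_{t-1}+(K+1)(\lambda_t-\lambda_{t-1})$. The first $s$ pickups of $Q_t$ contribute at least $F_s$ to $F_t$, so the remaining links have length at most $F_t-F_s$.
\end{proof}

\subsection{Scales and Candidates}

Let $A\ge10$ and $C$ be large absolute constants, fixed in Section~\ref{sec:levels}. We take $k$ large in terms of both. Set
\[
\ell=\lceil\log_2k\rceil,\qquad \Lambda=A\ell,\qquad T_j=\Lambda^j,\qquad R=3k\ell,\qquad \beta=\frac1R,\qquad \gamma=\frac{\beta}{C\ell^2}.
\]
Take a minimum spanning tree of $Q(t)$. Let $b_m(t)$ be the number of its edges with length in $(T_m/k^5,\,12T_m]$, and let $\Psi_j(t)=\sum_{m=1}^jb_m(t)$. An edge is counted for at most $1+\log_\Lambda(12k^5)\le\ell$ values of $m$. Therefore
\begin{equation}\label{eq:budget}
\Psi_j(t)+k\le R-1\qquad\text{for all }j,t.
\end{equation}
The \emph{candidates} of size $q$ within distance $\rho$ of $z$ are
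\[
\cC_t(z,q,\rho)=\{\bar Y: Y\subseteq Q(t),\ |Y|=q,\ D(\bar Y,z)\le\rho\}.
\]
For a step $u$ of request $t$, we also write $Q(u)$, $b_m(u)$, and so on.

\begin{lemma}\label{lem:net}
Let $m\ge1$, $q\le|z|\le k$, and $\delta=|z|-q$. The set $\cC_t(z,q,6T_m)$ has a subset of at most $(K+1)^{b_m(t)+2\delta}$ \emph{representatives} such that every candidate is within distance $T_{m-1}$ of a representative.
\end{lemma}
\begin{proof}
Deleting the tree edges longer than $12T_m$ splits $Q(t)$ into coarse components. Deleting those longer than $T_m/k^5$ splits it into fine components, of which there are $b_m(t)$ more. Two candidates with the same number of points in each fine component are within distance $kKT_m/k^5\le T_{m-1}$. It thus suffices to count the possible vectors of fine counts.

Let $\bar Y,\bar Y'$ be candidates with completions $U,U'$. Then $Y+U$ and $Y'+U'$ have a perfect matching of cost at most $12T_m$. All but at most $\delta$ points of $Y$ are matched into $Y'$, and these pairs lie within coarse components. So the coarse counts of $Y$ arise from those of $Y'$ by moving at most $\delta$ units, which leaves at most $K^{2\delta}$ possibilities. The coarse counts and $b_m(t)$ of the fine counts determine the rest.
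\end{proof}

\subsection{The Three Processes}

The \emph{score} of a process in a step is its miss probability plus $\gamma$ times its movement.

A \emph{mixture at temperature $\theta$} keeps a probability vector $w$ on a set of processes of equal size, called \emph{experts}. In a step in which expert $i$ has score $x_i$, it computes
\[
\varphi=-\theta\ln\sum_iw_ie^{-x_i/\theta}\ \ge0,\qquad w_i'=w_ie^{(\varphi-x_i)/\theta},
\]
and plays the $w'$-average of the experts' new distributions.

\begin{lemma}\label{lem:mix}
For every expert $i$, we have $\varphi=x_i+\theta\ln(w_i'/w_i)$. If all positions are within distance $\rho$ of each other, the score of the mixture in the step is at most $(1+\gamma\rho/\theta)\varphi$.
\end{lemma}
\begin{proof}
The identity is the definition of $w'$. Averaging it over $w'$ gives $\sum_iw_i'x_i\le\varphi$. Since $w_i\ge w_i'(1-\varphi/\theta)$, at most $\varphi/\theta$ of the weight changes experts. First move this weight, and then let the experts move.
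\end{proof}

We define three kinds of processes by mutual recursion. Each has a level and a center $z$ with $1\le|z|\le k$. Both $\Lad(0,z)$ and $\Cell(0,z)$ stay at $z$ forever. Now let $m,j\ge1$.

\paragraph{Windows.} The process $\Win(m,z,q)$, for $1\le q\le|z|$, runs in \emph{phases}. At the first step $u$ of a phase, it sets $b=b_m(u)$ and $\delta=|z|-q$, and takes the representatives of $\cC_u(z,q,6T_m)$. For each representative $y$, it starts $\Cell(m-1,y)$ and adds a fixed completion for $D(y,z)$ to all positions of this cell. It mixes these experts, starting from uniform weights, at temperature
\[
\theta=\frac{T_m}{(b+\delta+1)\ell^2}.
\]
If there are no candidates, it stays at $z$ during the phase. A new phase begins at the first step $u'$ with $b_m(u')<b/2$. There are thus $O(\ell)$ phases in total.

\paragraph{Ladders.} The process $\Lad(m,z)$ is a mixture at temperature $T_m/\ell$. Initially, its only expert is $\Lad(m-1,z)$. A step is a \emph{checkpoint} if, when the step begins, $\Lad(m,z)$ has accumulated score at least $T_m$ since the beginning of its previous checkpoint, or since its start if there was none. At the beginning of a checkpoint, all weights are multiplied by $1-\gamma$. The experts $\Win(m,z,q)$, $1\le q\le|z|$, are then started with weight $\gamma/|z|$ each.

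\paragraph{Cells.} The process $\Cell(j,z)$ runs in \emph{episodes}. In each episode it runs a fresh copy of $\Lad(j,y)$, where $y=z$ in the first episode. Consider a step $u$ after the first step of an episode, and let $x$ be the score of the current ladder before $u$. A new episode begins at $u$ if
\begin{equation}\label{eq:restart}
\cC_u(z,|z|,3T_j)\text{ has diameter at most }x/k^2\text{ and contains some }y'\text{ with }\|y'-y\|\le6x.
\end{equation}
The new episode uses $y'$ in place of $y$.

\paragraph{The final process.} As long as the requests seen so far have optimal cost $0$, stay at $X_0$, which covers them. While their optimal cost lies in $[T_J,T_{J+1})$, follow $\Lad(J+1,X_0)$, simulated from the very first step.

\begin{claim}\label{cl:radius}
Windows and ladders of level $m$ stay within distance $7T_m$ of their centers, and cells of level $j$ stay within $10T_j$. Moreover, the following hold for $\Lad(j,z)$.
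\begin{enumerate}[label=(\roman*),nosep]
\item If its inner copy of $\Lad(m,z)$, $m\le j$, has a checkpoint at or before step $u$, then the score of $\Lad(j,z)$ before step $u$ is at least $T_m$.
\item When its score is $x$, all its positions are within distance $7x$ of $z$.
\end{enumerate}
\end{claim}
\begin{proof}
The radii follow by induction from $6T_m+10T_{m-1}\le7T_m$ and $3T_j+7T_j=10T_j$. Let $m'$ be the largest level that has had a checkpoint, or $0$ if there is none. So far, $\Lad(j,z)$ has coincided with $\Lad(m',z)$. If $m'\ge1$, its score was at least $T_{m'}$ before that checkpoint. This gives (i) and (ii).
\end{proof}

\section{The Analysis}

\subsection{Setup}

Fix a request sequence with $T_J\le\OPT<T_{J+1}$. We compare the processes with the following hierarchy, which is constructed in Section~\ref{sec:hierarchy}. For a function $f$ on requests, write $f(s,t]=\sum_{s<i\le t}f(i)$.

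\begin{theorem}[Hierarchy]\label{thm:hierarchy}
There are multisets $Y_j(t)$, sets $E_0\supseteq\dots\supseteq E_J$ of requests, and a function $\tau\ge0$ with $\tau(0,n]=O(\OPT)$ that satisfy the following for all $s\le t$ and $0\le j\le J$.
\begin{enumerate}[label=(H\arabic*)]
\item $r_t\in Y_0(t)\subseteq\dots\subseteq Y_J(t)\subseteq Q(t)$ and $D(\bar Y_J(t),X_0)\le\OPT+T_J$.
\item If $E_j\cap(s,t]=\varnothing$, then $|Y_j(s)|=|Y_j(t)|$ and $\|\bar Y_j(t)-\bar Y_j(s)\|\le\tau(s,t]+T_j$.
\item $\sum_{i\,:\,t\in E_i}T_i\le k\,\tau(t)$.
\end{enumerate}
\end{theorem}

We call $\tau$ the \emph{clock} and the elements of $E_j$ the \emph{jumps} of level $j$. We assign the clock value and the jumps of a request to its first step. For an interval $I$ of steps, let $I^\circ$ be $I$ without its first step, and define
\[
\tau(I)=\sum_{u\in I^\circ}\tau(u),\qquad
\Gamma_{j,h}(I)=A\Lambda\Bigl(h\,\tau(I)+\sum_{i<j}T_i\,|E_i\cap I^\circ|\Bigr).
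\]
The sum of $\Gamma_{j,h}$ over disjoint subintervals of $I$ is at most $\Gamma_{j,h}(I)$. By (H3),
\begin{equation}\label{eq:gamma}
\Gamma_{j,h}(I)\le2A\Lambda R\,\tau(I)\qquad\text{for }h\le R.
\end{equation}

Call $I$ a \emph{$j$-block} if $E_j\cap I^\circ=\varnothing$ and $\tau(I)\le T_j$. By (H2), any two values of $\bar Y_j$ on a $j$-block have the same size and are within distance $2T_j$. Say that $z$ \emph{tracks level $j$} on $I$ if $|Y_j(u)|=|z|$ and $\|\bar Y_j(u)-z\|\le3T_j$ for all $u\in I$. We prove the following property by induction on $j=0,\dots,J$.

\begin{property}\label{prop:cell}
Suppose that $z$ tracks level $j$ on $I$, and that $\Psi_j(u)+|z|\le h\le R$ for all $u\in I$. Then $\Cell(j,z)$, started at the first step of $I$, has score at most $e^{\beta h}\bigl(AT_j+\Gamma_{j,h}(I)\bigr)$ on $I$.
\end{property}

For $j=0$, tracking forces $z=\bar Y_0(u)$, because nonzero distances are at least $10$. Then $z$ covers every request in $I$, and the score is zero.

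\subsection{Proof Idea}

We trace a route through the nested experts that stays close to the hierarchy. Whenever $Y_{m-1}$ jumps or the clock advances by $T_{m-1}$, the route waits for a checkpoint and enters a new window of level $m$. This adds $O(T_m)$ to the score. All jumps together then cost $\widetilde O(k)\cdot\OPT$, and the clock costs $\widetilde O(1)$ per unit for each window on the route.

The parameter $h$ is a budget that limits the number of nested windows. Suppose that an episode has run long enough to open a window of level $m$ and has not ended. By \eqref{eq:restart}, either the route passes to fewer taxis, or the skeleton has a tree edge at a scale between roughly $T_m$ and the level of the cell. In both cases, the budget drops. So the route is inside at most $R=\widetilde O(k)$ windows at any time, however many scales the instance has.

A window with many experts uses a low temperature. Entering it therefore still costs only $O(T_m)$, but it switches between experts more often. The resulting loss is a factor of at most $e^{\beta/2}$ per unit of budget consumed, so the losses multiply to a constant. The total score is $\widetilde O(k)\cdot\OPT$, and the movement is at most $1/\gamma=\widetilde O(k)$ times the score.

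\subsection{The Score at Each Level}\label{sec:levels}

The constants hidden by $O(\cdot)$ in this subsection do not depend on $A$ or $C$. In each claim, the process starts at the first step of $I$, we have $1\le h\le R$, and Property~\ref{prop:cell} is assumed for all levels below that of the process. Note that $e^{\beta h}\le e$.

\begin{claim}[Windows]\label{cl:window}
Let $1\le m\le J+1$, and let $I$ be an $(m-1)$-block on which $|Y_{m-1}|=q$. Suppose that for all $u\in I$,
\[
D(\bar Y_{m-1}(u),z)\le6T_m,\qquad \Psi_m(u)+|z|\le h,\qquad \Psi_{m-1}(u)+q\le h-1.
\]
Then $\Win(m,z,q)$ has score at most $e^{\beta(h-1/2)}\bigl(O(T_m)+\Gamma_{m-1,h-1}(I)\bigr)$ on $I$.
\end{claim}
\begin{proof}
Consider a phase $I'\subseteq I$ with parameters $b,\delta,\theta$, and let $\kappa=\max\{1,\delta+b/2\}$. Throughout the phase we have $b_m(u)\ge b/2$, and hence $\Psi_{m-1}(u)+q\le h-\kappa$.

At the first step of $I'$, $\bar Y_{m-1}$ is a candidate, so it is within $T_{m-1}$ of a representative $y$. Since $I'$ is an $(m-1)$-block, $y$ tracks level $m-1$ on $I'$. By Property~\ref{prop:cell} and $AT_{m-1}=T_m/\ell$, the expert for $y$ has score at most
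\[
e^{\beta(h-\kappa)}\bigl(T_m/\ell+\Gamma_{m-1,h-1}(I')\bigr).
\]
By Lemmas~\ref{lem:net} and~\ref{lem:mix}, the sum of $\varphi$ over the phase exceeds this by at most $\theta(b+2\delta)\ln(K+1)=O(T_m/\ell)$.

All positions are within $14T_m$ of each other, and $b+\delta+1\le3\kappa$. For $C\ge84$, the factor in Lemma~\ref{lem:mix} is thus at most $1+42\gamma\ell^2\kappa\le e^{\beta\kappa/2}$. Moving to the initial mixture of the phase adds $14\gamma T_m\le T_m/\ell$. Since $1\le\kappa\le h$, the phase has score at most $e^{\beta(h-1/2)}\bigl(O(T_m/\ell)+\Gamma_{m-1,h-1}(I')\bigr)$. Sum over the $O(\ell)$ phases.
\end{proof}

\begin{claim}[Ladders]\label{cl:ladder}
Let $1\le j\le J+1$, let $u_0$ be the first step of $I$, and let $\Delta\ge D(\bar Y_{j-1}(u_0),z)$. Suppose that the following hold for all $u\in I$.
\begin{enumerate}[label=(\alph*),nosep]
\item $D(\bar Y_{j-1}(u),z)\le6T_j$ and $\Psi_j(u)+|z|\le h$.
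\item If $1\le m\le j$, the score of $\Lad(j,z)$ before $u$ is at least $T_m$, and $D(\bar Y_{m-1}(u),z)\le6T_m$, then $\Psi_{m-1}(u)+|Y_{m-1}(u)|\le h-1$.
\end{enumerate}
Then the score of $\Lad(j,z)$ on $I$ is at most
\[
\bigl(1+O(\gamma\ell^2)\bigr)\,e^{\beta(h-1/2)}\bigl(A\min\{\Lambda\Delta,T_j\}+\Gamma_{j,h}(I)\bigr).
\]
\end{claim}
\begin{proof}
Define prefixes $I_0\subseteq\dots\subseteq I_j=I$ as follows. For $m<j$, let $I_m$ be empty if $\Delta>T_m$. Otherwise, let $I_m$ be the longest prefix of $I$ that is an $m$-block. For $m<j$ and $u\in I_m$, we have $D(\bar Y_m(u),z)\le\Delta+2T_m\le3T_m$. Together with (a), this gives
\begin{equation}\label{eq:inball}
D(\bar Y_{m-1}(u),z)\le6T_m\qquad(1\le m\le j,\ u\in I_m).
\end{equation}
Let $S_m$ be the score of the inner copy of $\Lad(m,z)$ on $I_m$. On $I_0$, the distance $D(\bar Y_0(u),z)$ is at most $3$ and hence zero. So $z$ covers every request there, and $S_0=0$.

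\paragraph{One level.} Let $1\le m\le j$. Partition $I_m\setminus I_{m-1}$ greedily, from left to right, into maximal $(m-1)$-blocks. In the mixture $\Lad(m,z)$, follow the expert $\Lad(m-1,z)$ during $I_{m-1}$. In each block, wait for the first checkpoint. If there is one, follow the window with $q=|Y_{m-1}|$ that starts there until the block ends.

A single step has score at most $1+14\gamma T_m\le2T_m$, so each wait has score at most $3T_m$. Claim~\ref{cl:window} applies to each followed window, by \eqref{eq:inball}, (a), (b), and Claim~\ref{cl:radius}(i).

Now sum the identity of Lemma~\ref{lem:mix} along the followed experts. Each window starts with weight at least $\gamma/k$, which contributes $(T_m/\ell)\ln(k/\gamma)=O(T_m)$. There are at most $S_m/T_m$ checkpoints. Each contributes $O(\gamma T_m)$ through the factor $1-\gamma$, and it adds at most $7\gamma^2T_m$ to the score by moving weight $\gamma$ to $z$. The factor in Lemma~\ref{lem:mix} is $1+14\gamma\ell$. Hence there is an absolute constant $c\ge1$ such that, with
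\[
Z_m=e^{\beta(h-1/2)}\sum_{\text{blocks }I'\text{ of }I_m\setminus I_{m-1}}\bigl(cT_m+\Gamma_{m-1,h-1}(I')\bigr),
\]
we have
\begin{equation}\label{eq:rec}
S_m\le S_{m-1}+Z_m+O(\gamma\ell)\,S_m\cdot\mathbf 1[S_m\ge T_m].
\end{equation}
To justify the indicator, suppose that $S_m<T_m$. If there is a block, then $Z_m\ge T_m>S_m$. Otherwise $I_m=I_{m-1}$, there is no checkpoint, and $S_m=S_{m-1}$.

\paragraph{Counting the blocks.} Let $v$ be the first step of a block of $I_m\setminus I_{m-1}$. There are three cases.
\begin{itemize}
\item $v=u_0$. This happens for at most one block overall. Here $\Delta>T_{m-1}$, so $T_m\le\min\{\Lambda\Delta,T_j\}$.
\item $v\in E_{m-1}\cap I^\circ$. This jump contributes $AT_m$ to $\Gamma_{j,h}(I)$ and nothing to any $\Gamma_{m'-1,h-1}(I')$.
\item Otherwise, the preceding $(m-1)$-block $I''$, which may be $I_{m-1}$, has $\tau(I'')+\tau(v)>T_{m-1}$. The charges with $I''\ne I_{m-1}$ use disjoint steps, so their values $T_{m-1}$ sum to at most $\tau(I)$. There is at most one other charge per level, and these form a geometric sum of at most $2\tau(I)$.
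\end{itemize}
We now fix $A\ge3c$. The three cases give
\begin{equation}\label{eq:blocks}
\sum_{m=1}^jZ_m\le e^{\beta(h-1/2)}\bigl(A\min\{\Lambda\Delta,T_j\}+\Gamma_{j,h}(I)\bigr).
\end{equation}

\paragraph{Summing over the levels.} For $m<j$, we have $\tau(I_m)\le T_m$. The same count applied to $I_m$, together with \eqref{eq:gamma}, gives $Z_m=O(A\Lambda R\,T_m)$. By \eqref{eq:rec}, $S_m\le2S_{m-1}+2Z_m$. Since $\Lambda\ge10$, it follows that $S_m=O(A\Lambda R\,T_m)\le k^2T_m$ for all $m<j$.

Let $S=\max_mS_m$. The levels $m<j$ with $k^2T_m\le S$ have $\sum S_m\le2S$. Only $O(\ell)$ other levels can have $T_m\le S$. Summing \eqref{eq:rec} therefore gives $S\le\sum_mZ_m+O(\gamma\ell^2)S$, and the claim follows from \eqref{eq:blocks}.
\end{proof}

\begin{claim}[Cells]\label{cl:cell}
Property~\ref{prop:cell} holds for every level $1\le j\le J$.
\end{claim}
\begin{proof}
By tracking, $\bar Y_j(u)\in\cC_u(z,|z|,3T_j)$ for all $u\in I$. We check that Claim~\ref{cl:ladder} applies to each episode. Its center $y$ is within $3T_j$ of $z$, and $Y_{j-1}\subseteq Y_j$. This gives (a).

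For (b), let the score of the ladder before $u$ be $x\ge T_m$, and let $D(\bar Y_{m-1}(u),y)\le6T_m$. If $|Y_{m-1}(u)|<|z|$, the conclusion is immediate. Otherwise $Y_{m-1}(u)=Y_j(u)$, so some candidate is within $6x$ of $y$. The episode did not end at $u$. By \eqref{eq:restart}, two candidates are therefore at some distance $\rho$ with $T_m/k^2<\rho\le6T_j$.

It follows that the spanning tree of $Q(u)$ has an edge with length in $[\rho/(kK),\rho]$. Indeed, an optimal matching between the two candidates stays inside the components obtained by deleting the edges longer than $\rho$. Without such an edge, these components would have diameter less than $\rho/k$, and the matching would cost less than $\rho$. The length of this edge lies in $(T_m/k^5,12T_j]$, so one of $b_m(u),\dots,b_j(u)$ counts it. Thus $\Psi_{m-1}(u)\le\Psi_j(u)-1$, which proves (b).

For the first episode, take $\Delta=3T_j$. For a later episode, both $y$ and $\bar Y_j$ are candidates at its first step. By \eqref{eq:restart}, we may take $\Delta=x/k^2$, where $x$ is the score of the previous ladder. Let $X$ be the total score of all the ladders on $I$. Since $A\Lambda/k^2\le\gamma$, Claim~\ref{cl:ladder} yields
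\[
X\le\bigl(1+O(\gamma\ell^2)\bigr)e^{\beta(h-1/2)}\bigl(AT_j+\gamma X+\Gamma_{j,h}(I)\bigr).
\]
By Claim~\ref{cl:radius}(ii), the movement at the end of an episode of score $x$ is at most $7x+6x$. The score of the cell is therefore at most
\[
(1+13\gamma)X\le\bigl(1+O(\gamma\ell^2)\bigr)e^{\beta(h-1/2)}\bigl(AT_j+\Gamma_{j,h}(I)\bigr).
\]
As $\gamma\ell^2=\beta/C$, we can fix $C$ so that the first factor is at most $e^{\beta/2}$.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Claim~\ref{cl:ladder} to $\Lad(J+1,X_0)$ on all steps, with $h=R$ and $\Delta=6T_{J+1}$. Its hypotheses follow from (H1) and \eqref{eq:budget}. By \eqref{eq:gamma} and $T_{J+1}\le\Lambda\cdot\OPT$, the score is $O(\Lambda R)\cdot\OPT=O(k\ell^2)\cdot\OPT$. This bounds the expected number of misses. The movement is at most $1/\gamma=O(k\ell^3)$ times the score, which is $O(k^2\ell^5)\cdot\OPT$.

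For each $J'<J$, the final process follows $\Lad(J'+1,X_0)$ only within a prefix of optimal cost less than $T_{J'+1}$. The same bound applied to that prefix gives $O(k^2\ell^5)\,T_{J'+1}$, and these terms sum to $O(k^2\ell^5)\cdot\OPT$. Changing ladders adds $O(T_{J+1})$ movement in total. Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

\section{Constructing the Hierarchy}\label{sec:hierarchy}

It remains to prove Theorem~\ref{thm:hierarchy}. The construction is offline, and all schedules other than the $Q_t$ are for all $n$ requests. We start from an optimal solution and make births cheaper at each level. Taxis that are far from the skeleton are then removed and born again when they are needed.

Order the \emph{events} as pickup $1$, drop-off $1$, pickup $2$, and so on. Pickup $p$ has \emph{date} $\lambda_{p-1}$ and drop-off $i$ has date $\lambda_i$, so dates are nondecreasing. The \emph{duration} of a link is the difference between the dates of its ends, and $\dur(M)$ is the total duration of $M$. The \emph{cut} $t$ lies between pickup $t$ and drop-off $t$. Thus $(i,p)$ \emph{crosses} cut $t$ if $i<t<p$.

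Let $M(t)$ consist of $r_t$ and the points $s_i$ of the links of $M$ that cross cut $t$. Let $c_M(t)$ be the length of the link at pickup $t$, or $0$ if there is none. If drop-off $t-1$ and pickup $t$ are both matched, the latter to $i$, then $\bar M(t)-\bar M(t-1)=r_t-s_i$. In this case,
\begin{equation}\label{eq:step}
\|\bar M(t)-\bar M(t-1)\|=c_M(t).
\end{equation}

\subsection{A Reference Schedule for Each Scale}

The schedules $Q_t$ may change completely from one request to the next. We first find a single schedule that is close to $Q(t)$ for every $t$. For $\pi>0$, let $P$ minimize
\[
\len(P)+2\dur(P)+\pi B(P),
\]
breaking ties by minimizing $\sum_{(i,p)\in P}(p-i)$. Every link of $P$ has length at most $\pi$, since deleting a link creates one birth.

\begin{lemma}\label{lem:reference}
For every $t$, we have $D(P(t),Q(t))=O(k\pi)$. The links of $P$ with both dates in a given interval of length $x$ have total length $O(k(x+\pi))$.
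\end{lemma}
\begin{proof}
Fix $t$, and define the \emph{age} of an event to be $\lambda_t$ minus its date. Let $e\in P$ cross cut $t$, and let $i_0$ be its drop-off. Follow the maximal alternating path
\[
(i_0,p_1)\in Q_t,\quad(i_1,p_1)\in P,\quad(i_1,p_2)\in Q_t,\quad\dots
\]
The paths for different $e$ are disjoint. Let $a_l$ and $c_l$ be the total lengths of the first $l$ links on the path from $Q_t$ and from $P$, respectively. In $Q_t$, we could exchange the links up to $p_l$ and make $p_l$ a birth. By optimality,
\begin{equation}\label{eq:Qopt}
a_l\le c_{l-1}+\age(p_l).
\end{equation}

Suppose that $p_l$ is a birth of $P$. Delete $e$ from $P$ and exchange the links up to $p_l$. The number of births is unchanged. The durations telescope, and the pickup of $e$ has date at least $\lambda_t$. So the objective changes by at most $a_l-c_{l-1}-2\age(p_l)\le0$, and the tie-breaking sum strictly decreases. This is impossible. Hence the path ends at a drop-off that is unmatched in $Q_t$, and thus at a point of $Q(t)$.

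Deleting $e$ and exchanging the links up to $i_l$ adds one birth to $P$. Therefore
\[
0\le a_l-c_l-2\age(i_l)+\pi.
\]
This gives $c_l\le a_l+\pi$. With \eqref{eq:Qopt} and $\age(p_l)\le\age(i_l)$, it also gives $\age(i_l)\le\pi$. All pickups on the paths thus have age at most $\pi$. By Lemma~\ref{lem:rent}, the links of $Q_t$ on all the paths have total length at most $(K+1)\pi$. There are fewer than $K$ paths, so their total length is $O(k\pi)$. This proves the first statement. In particular, $|P(t)|\le K$.

For the second statement, let $a$ be the first drop-off and $b$ the last pickup of the links in question. Delete from $P$ all links with drop-off in $[a,b)$ or pickup in $(a,b]$. Insert the links of $Q_{b-1}$ with drop-off at least $a$. These have length at most $(K+1)x$ by Lemma~\ref{lem:rent}, and duration at most $Kx$. There are at most $2K$ new births: one for each chain of $Q_{b-1}$, one at $b$, and one for each deleted link that crosses cut $b$. By optimality of $P$, the deleted length is at most $(3K+1)x+2K\pi$.
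\end{proof}

\subsection{Passing from One Level to the Next}

Let $\Phi_\pi(M)=\len(M)+3\dur(M)+\pi B(M)$.

\begin{lemma}\label{lem:refine}
Let $\pi>0$, and let $M$ be a schedule with $|M(t)|\le k$ for all $t$. There are a schedule $N$ and a function $g\ge0$ on requests such that, for all $s\le t$,
\begin{enumerate}[label=(\roman*)]
\item $G:=\Phi_\pi(M)-\Phi_\pi(N)\ge0$;
\item $D(N(t),M(t))=O(k\pi)$ and $D(N(t),Q(t))=O(k\pi)$;
\item $c_M(s,t]\le c_N(s,t]+g(s,t]+O(k\pi)$ and $g(0,n]\le2G+\pi B(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the reference schedule for $\pi$. In $M\triangle P$, direct the $M$-links forward in time and the $P$-links backward. The components are directed paths and cycles. A directed subpath is \emph{forward} if its last event is later than its first. Its \emph{advance} is its last date minus its first date. This equals the duration of its $M$-links minus the duration of its $P$-links.

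A \emph{run} is a forward subpath that begins and ends with an $M$-link. For a run $S$ with advance $x$, let $\len_M(S)$ and $\len_P(S)$ be the lengths of its two kinds of links. Its \emph{gain} is $\len_M(S)-\len_P(S)+3x$. The run is \emph{tame} if its gain is less than $2\pi$. Inserting the $M$-links of $S$ into $P$ and deleting the conflicting links adds at most one birth. By optimality of $P$, we get $\len_M(S)-\len_P(S)+2x+\pi\ge0$. Hence every tame run satisfies
\begin{equation}\label{eq:tame}
x<3\pi\qquad\text{and}\qquad\len_M(S)<\len_P(S)+2\pi.
\end{equation}

\paragraph{The construction.} Start with $N=M$. To \emph{switch} a subpath, replace its $M$-links in $N$ by its $P$-links. This removes the subpath from $N\triangle P$.
\begin{enumerate}
\item While $N\triangle P$ contains a run that is not tame, switch an inclusion-minimal such run.
\item Switch every remaining component of $N\triangle P$ that is a forward path.
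\end{enumerate}
Call the switched paths \emph{pieces}. They are link-disjoint. A run is tame if it is a proper subpath of a piece or lies in an unswitched component.

A switch in stage 1 adds one birth, so it lowers $\Phi_\pi$ by at least $\pi$. In stage 2, making the opposite exchange in $P$ would not lower $\len+2\dur+\pi B$. The switch therefore does not raise this quantity for $N$. It does not raise $\dur(N)$ either, since the path is forward. This proves (i).

\paragraph{Proximity.} Fix a cut $t$. Along a piece or an unswitched component, the links that cross the cut alternate between $M$ and $P$. Consider consecutive crossing links $e\in M$ and $f\in P$, in either order. Let $S$ consist of $e$ and the links strictly between $e$ and $f$. Then $S$ begins before the cut and ends after it, so it is a run. It omits $f$, so it is tame, as is every run inside it.

If $e$ comes first, apply \eqref{eq:tame} to the prefixes of $S$ that end at pickups. If $f$ comes first, apply it to the suffixes that begin at drop-offs. In both cases, the $P$-links of $S$ have all their dates within $3\pi$ of $\lambda_t$. Also by \eqref{eq:tame}, the drop-off points of $e$ and $f$ are within distance $2\len_P(S)+3\pi$. Disjoint pairs $(e,f)$ give link-disjoint runs $S$. By Lemma~\ref{lem:reference}, any $k$ or fewer disjoint pairs thus have total distance $O(k\pi)$.

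A piece is forward, so it has at least as many $M$-crossings as $P$-crossings. We can therefore pair each of its $P$-crossings with a distinct consecutive $M$-crossing. This matches $N(t)$ injectively into $M(t)$ at cost $O(k\pi)$, and shows that $|N(t)|\le k$. An unswitched component has at least as many $P$-crossings as $M$-crossings. Pairing in the other direction matches $N(t)$ injectively into $P(t)$ at cost $O(k\pi)$. Lemma~\ref{lem:reference} now gives (ii).

\paragraph{The cost of an interval.} For each piece $S$ with $\len_M(S)>\len_P(S)$, distribute the excess $\len_M(S)-\len_P(S)$ over the pickups of its $M$-links, in proportion to their lengths. This defines $g$. In stage 1, the excess is at most the gain, which is at most twice the decrease of $\Phi_\pi$. In stage 2, the excess is at most the decrease of $\Phi_\pi$, plus $\pi$ if the switch increases the number of births. Each such switch creates a distinct birth of the final schedule $N$. Hence $g(0,n]\le2G+\pi B(N)$.

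In any piece $S$, the removed length not covered by $g$ is at most $\len_P(S)$. If all pickups of $S$ lie in $(s,t]$, this length is counted in $c_N(s,t]$. It remains to bound $\sum\len_P(S)$ over the pieces that cross cut $s$ or cut $t$.

Consider a piece that contains a $P$-link. Each of its subpaths has advance less than $6\pi$. To see this, trim any $P$-links from the ends of the subpath, which does not decrease the advance. If the whole piece remains, split it at a $P$-link. Each resulting part is either not forward or a tame run. Since the piece itself is forward, each subpath also has advance greater than $-12\pi$. So all dates of the piece are within $12\pi$ of each other. The pieces in question therefore have all their dates within $12\pi$ of $\lambda_s$ or $\lambda_t$. By Lemma~\ref{lem:reference}, their $P$-links have total length $O(k\pi)$. This proves (iii).
\end{proof}

\subsection{Combining the Levels}

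\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
Let $\pi_j=T_j/(C_0k)$ for a large absolute constant $C_0$. Let $N_{J+1}$ be the schedule of a lazy optimal solution, in which the first pickup of each taxi is a birth. It has at most $k$ births, and $\dur(N_{J+1})\le k\lambda_n\le\OPT$ by Lemma~\ref{lem:rent}. For $j=J,\dots,0$, apply Lemma~\ref{lem:refine} to $N_{j+1}$ and $\pi_j$ to obtain $N_j$, $g_j$, and $G_j$. Telescoping gives
\[
\Phi_{\pi_0}(N_0)+\sum_{j=0}^JG_j+\sum_{j=1}^J(\pi_j-\pi_{j-1})B(N_j)=\Phi_{\pi_J}(N_{J+1})\le5\cdot\OPT.
\]
Consequently,
\begin{equation}\label{eq:total}
\len(N_0)+\sum_{j=0}^J\pi_jB(N_j)+\sum_{j=0}^Jg_j(0,n]=O(\OPT).
\end{equation}

\paragraph{Jumps and clock.} Put $t\in E_j$ if pickup $t$ or drop-off $t-1$ is unmatched in some $N_i$ with $j\le i\le J$. A schedule has as many unmatched drop-offs as births, so $|E_j|\le2\sum_{i=j}^JB(N_i)$. By \eqref{eq:total}, $\sum_jT_j|E_j|=O(k)\cdot\OPT$. Define
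\[
\tau(t)=c_{N_0}(t)+\sum_{j=0}^Jg_j(t)+\frac1k\sum_{j\,:\,t\in E_j}T_j.
\]
Then $\tau(0,n]=O(\OPT)$, and (H3) holds. Summing Lemma~\ref{lem:refine}(iii) over the levels below $j$ gives $c_{N_j}(s,t]\le\tau(s,t]+O(k\pi_j)$. If $E_j\cap(s,t]=\varnothing$, then \eqref{eq:step} shows that $N_j(s)$ and $N_j(t)$ have equal size and that
\begin{equation}\label{eq:drift}
\|\bar N_j(t)-\bar N_j(s)\|\le\tau(s,t]+O(k\pi_j).
\end{equation}

\paragraph{The configurations.} Fix $t$ and omit it from the notation. By Lemma~\ref{lem:refine}(ii), there is a multiset $Y_j'\subseteq Q$ with $\|Y_j'-N_j\|=O(k\pi_j)$. For large $C_0$, this distance is less than $10$ when $j=0$. Hence $Y_0:=Y_0'$ equals $N_0$ and contains $r_t$.

Given $Y_{j-1}$, take an optimal injection of $Y_{j-1}$ into $Y_j'$ that fixes their common points. Obtain $Y_j$ by adding the unmatched points of $Y_j'$ to $Y_{j-1}$. Then $Y_{j-1}\subseteq Y_j\subseteq Q$ and $\|Y_j-Y_j'\|=D(Y_{j-1},Y_j')$. Lemma~\ref{lem:refine}(ii) and the triangle inequality give
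\[
\|Y_j-N_j\|\le\|Y_{j-1}-N_{j-1}\|+O(k\pi_j).
\]
The sum is geometric, so $\|Y_j-N_j\|=O(k\pi_j)$.

For large $C_0$, this bound and \eqref{eq:drift} give (H2). Finally, $N_{J+1}(t)$ is contained in the optimal configuration $X_t$ at pickup $t$, and $\|\bar X_t-X_0\|\le\OPT$. Hence $D(\bar Y_J(t),X_0)\le\OPT+O(k\pi_J)\le\OPT+T_J$, which completes (H1).
\end{proof}

\subsection*{AI Methodology}
The algorithm, the proofs, and the text of this paper were produced by an AI system, with~\cite{CHP26} as the starting point.

\appendix
\section{The Quadratic Lower Bound}\label{app:lower}

In the problem of chasing sets of size $w$, a player in a metric space receives sets $S_1,S_2,\ldots$ of at most $w$ points. It must move into each set in turn and pays the distance traveled. Bubeck, Coester, and Rabani~\cite{BCR23} proved that for every $w$, there is a metric space on which every randomized algorithm for this problem has competitive ratio $\Omega(w^2)$ against oblivious adversaries.

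Our reduction uses the folklore view of $k$ servers on $k+1$ points as one moving hole. Free rides let us move the $k+1$ points themselves. Unlike in~\cite{CK19}, the requests do not depend on the algorithm's choices.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $w=\lfloor(k+1)/2\rfloor$. Keep $k+1$ \emph{slots}, each holding a point, in two groups of at least $w$ slots. Initially, all slots and all taxis are at the player's starting point. When $S_t$ arrives, rewrite the slots of one group, one at a time, so that the group lists $S_t$, possibly with repetitions. Then do the same for the other group. The groups take turns going first. Whenever a slot is rewritten from $a$ to $b$, issue the taxi request $(a,b)$.

Consider a lazy taxi algorithm. Its configuration is always the multiset of slot values with one point removed, which we call the \emph{hole}. Indeed, if it has a taxi at $a$, the request is free and the hole stays where it is. Otherwise the hole is at $a$. Serving from a point $c$ then costs $d(a,c)$ and moves the hole to $c$. After both groups are rewritten, the hole lies in $S_t$. The hole is therefore an online chasing algorithm whose cost is at most that of the taxi algorithm.

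Conversely, let $x_t\in S_t$ be an optimal chasing solution. When $S_t$ arrives, the offline taxis leave empty a slot that holds $x_{t-1}$ in the group that goes second. All requests are free except the one that rewrites this slot. Serve that request with the taxi of a slot holding $x_t$ in the other group, at cost $d(x_{t-1},x_t)$. The empty slot is now in the group that goes second for $S_{t+1}$.

The optimal taxi cost is thus at most the optimal chasing cost. A $\rho$-competitive $k$-taxi algorithm hence gives a $\rho$-competitive algorithm for chasing sets of size $w$, and so $\rho=\Omega(k^2)$.
\end{proof}

\end{document}
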